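\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
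\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\onb}{\operatorname{onb}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rW}{{}^{r}W}

\begin{document}

\begin{center}
{\LARGE\boldmath\bf $C^*$-tensor categories associated with Coxeter groups\\[0.5ex] and their $L^2$-Betti numbers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the Hecke algebra of any Coxeter system with labels in $\{2,3,\infty\}$, taken at the parameter $q=(3+\sqrt5)/2$, is the fusion algebra of a rigid $C^*$-tensor category.
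In particular, we obtain a unitary fusion category for every $ADE$ Dynkin diagram.
The $L^2$-Betti numbers of these categories are the weighted $L^2$-Betti numbers of the Coxeter group.
In affine type of dimension $n\geq 2$, the category has property~(T), all its proper subcategories are finite, and it has exactly one nonzero $L^2$-Betti number.
This number occurs in degree $n$ and is given by the same formula as for a $p$-adic group.
As an application, we find an irreducible subfactor of index $(9+3\sqrt5)/2$ whose standard invariant has property~(T) and second $L^2$-Betti number $1/12$.
\end{abstract}

\section{Introduction}

Popa, Shlyakhtenko and Vaes \cite{psv} attached homology groups and $L^2$-Betti numbers to rigid $C^*$-tensor categories, and thereby to standard invariants of subfactors.
For the category of Hilbert spaces graded over a discrete group, one gets back the usual invariants of that group.
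Beyond groups, nonzero values have been hard to come by.
All $L^2$-Betti numbers vanish for infinite amenable categories, for the Temperley--Lieb--Jones categories and for the infinite quantum permutation groups \cite{psv,krvv}.
The basic non-vanishing results are in degree one and concern categories of a free nature, such as the Fuss--Catalan categories and the representation categories of the free unitary quantum groups.
Higher degrees are then reached by taking products.

For locally compact groups, buildings provide a rich supply of examples \cite{dj,ddjo}.
The group $\mathrm{SL}_{n+1}(\QQ_p)$, $n\geq 2$, has property~(T) and a single nonzero $L^2$-Betti number.
When an Iwahori subgroup has measure $1$, that number is
\begin{equation}\label{eq:padic}
\beta^{(2)}_n\big(\mathrm{SL}_{n+1}(\QQ_p)\big)=\frac{(p-1)^{n+1}}{p^{n+1}-1}\,.
\end{equation}
Arano and Vaes \cite{av} turned any totally disconnected group $G$ with a compact open subgroup $K$ into a rigid $C^*$-tensor category $\cC_f(K<G)$, and one might hope to import \eqref{eq:padic} in this way.
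Valvekens \cite{val} showed that this fails: for non-discrete $G$, the normal subcategory $\Rep_f(K)$ forces all $L^2$-Betti numbers of $\cC_f(K<G)$ to be zero.
He also proved that the numbers $\beta^{(2)}_n(G)$ are realised by quasi-regular inclusions coming from Hecke pairs, and asked what accounts for the difference between the two settings.
It remained unclear whether a tensor category can have the homological behaviour of a $p$-adic group.

There is a similar shortage of categories with property~(T) \cite{popa,pv}.
The infinite examples that we know of are built from discrete groups (e.g.\ \cite{bnp}), from totally disconnected groups \cite{av,vv}, or from $q$-deformations of compact Lie groups of higher rank \cite{arano,pv,cjones}.

In this article we construct a family of categories that addresses both points.
Write $\varphi=(1+\sqrt5)/2$ and $q=\varphi^2$.
The fusion rule $X^2=1+X$ of the Fibonacci category is the quadratic relation of a Hecke algebra with parameter $q$.
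Our first main result (Theorem~\ref{thm:main}) says that for \emph{every} Coxeter system $(W,S)$ with labels $m_{st}\in\{2,3,\infty\}$, the Hecke algebra at this parameter is the fusion algebra of a rigid $C^*$-tensor category $\cC_W$.
The irreducible objects of $\cC_W$ are indexed by $W$.

Categories with these fusion rules were known for $|S|\leq 2$.
The labels $2$ and $\infty$ correspond to the tensor product and the free product \cite{bj} of two Fibonacci categories.
The label $3$ appears as a sporadic case in the classification results of Izumi, Morrison and Penneys \cite{imp} and of Liu \cite{liu}.
Theorem~\ref{thm:main} places that sporadic example in an infinite family of unitary fusion categories, one for each $ADE$ diagram.
To the best of our knowledge, these fusion categories are new for all connected diagrams with at least three vertices.

Our second main result (Theorems~\ref{thm:homology}--\ref{thm:affine}) computes the homology of $\cC_W$.
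The $L^2$-Betti numbers turn out to be Dymara's weighted $L^2$-Betti numbers of $W$ \cite{dymara}.
If $W$ is an irreducible affine Coxeter group of dimension $n\geq2$, then $\cC_W$ has property~(T), its cohomology with unitary coefficients vanishes in all degrees strictly between $0$ and $n$, and $\beta^{(2)}_n(\cC_W)>0$.
In type $\tilde A_n$, the value is the right-hand side of \eqref{eq:padic} with $p$ replaced by $q$.
These categories are quite unlike the earlier examples with property~(T): every nontrivial irreducible object has irrational dimension, and every proper full subcategory is finite.
They give rise to irreducible property~(T) subfactors of index $(n+1)\varphi^2$.

The construction is elementary and does not rely on \cite{imp,liu}.
We realise $\cC_W$ on spaces of paths in a graph with vertex set $W$, as the category of operators that commute with one Fibonacci symmetry for each element of $S$.
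In Ocneanu's language (see \cite{ek}), we take the flat part of an explicit connection.
The idea of playing left and right multiplication against each other goes back to the classical construction of the Hecke algebra \cite[Ch.~IV, \S2, Ex.~23]{bourbaki}.
The key point is that a lemma of Deodhar reduces flatness to rank two, where it can be checked by hand.
On the homological side, we adapt the length filtration of the Davis complex \cite{davis,dymara} to the tube algebra, and then use the spectral method of Garland \cite{garland} in the form developed in \cite{dj,kassabov,go}.

\section{Preliminaries}

\subsection{Coxeter groups and Hecke algebras}\label{sec:coxeter}

Throughout, $(W,S)$ is a Coxeter system with $S$ finite and $m_{st}\in\{2,3,\infty\}$ for all $s\neq t$.
We write $e$ for the identity and $\ell$ for the length function.
A subset $J\subset S$ generates a subgroup $W_J$, and is called \emph{spherical} if $W_J$ is finite.
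Put
\[
D(w)=\{s\in S\mid \ell(ws)<\ell(w)\}\,,\qquad W^J=\{w\in W\mid D(w)\cap J=\emptyset\}\,.
\]
We use the following standard facts \cite{bb,davis}, and their mirror images under $w\mapsto w^{-1}$.
\begin{enumerate}[(C1)]
\item Each $w\in W$ is uniquely a product $gz$ with $g\in W^J$ and $z\in W_J$. Moreover, $\ell(gz)=\ell(g)+\ell(z)$.
\item (Deodhar's lemma \cite{deodhar}.) If $g\in W^J$ and $r\in S$, then either $rg\in W^J$, or $rg=gs$ for some $s\in J$.
\item The set $D(w)$ is spherical for every $w\in W$.
\item Any two reduced words for the same element are related by a sequence of braid moves.
\end{enumerate}

Let $\cH$ be the $*$-algebra with basis $(X_w)_{w\in W}$, involution $X_w^*=X_{w^{-1}}$ and product determined by
\begin{equation}\label{eq:hecke}
X_wX_s=\begin{cases} X_{ws} & s\notin D(w)\,,\\ X_{ws}+X_w & s\in D(w)\,.\end{cases}
\end{equation}
Since $q-1=\varphi$, the elements $T_s=\varphi X_s$ satisfy $T_s^2=(q-1)T_s+q$, so $\cH$ is the Hecke algebra with parameter $q$.
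It has a character $\varrho(X_w)=\varphi^{\ell(w)}$ and a trace $\tau(X_w)=\delta_{w,e}$.
The basis $(X_w)$ is orthonormal for $\tau$, so the GNS space is $\ell^2(W)$.

Denote the growth series of $W_J$ by $W_J(t)=\sum_{z\in W_J}t^{\ell(z)}$.
For spherical $J$, put
\[
P_J=\frac1{W_J(q)}\sum_{z\in W_J}\varphi^{\ell(z)}X_z\,.
\]
This is a self-adjoint idempotent with $X_sP_J=P_JX_s=\varphi P_J$ for $s\in J$.
In any $*$-representation of $\cH$, it is the projection onto the vectors on which every $X_s$, $s\in J$, acts as $\varphi$.
In particular, $P_J=\bigwedge_{s\in J}P_s$, and $P_IP_J=P_J$ when $I\subset J$.

Consider the complex of Hilbert spaces with terms
\begin{equation}\label{eq:davis}
\bigoplus_{J_0\subsetneq\cdots\subsetneq J_k}\ell^2(W)P_{J_0}\,,\qquad k\geq0\,,
\end{equation}
where the sum runs over chains of spherical subsets.
The differential is $\sum_i(-1)^i\partial_i$, where $\partial_i$ omits $J_i$ from the chain; on coefficients, $\partial_0$ is right multiplication by $P_{J_1}$ and the other $\partial_i$ are the identity.
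This is the weighted $L^2$-chain complex of the Davis complex of $W$.
The von Neumann dimensions of its reduced homology spaces with respect to $\tau$ are the \emph{weighted $L^2$-Betti numbers} $b_k^q(W)$ of \cite{dymara,ddjo}.

\subsection{Rigid \texorpdfstring{$C^*$}{C*}-tensor categories}

We refer to \cite{nt} for the general theory and use the notation of \cite{psv,val}.
Thus $\eps$ is the unit object, tensor products of objects are written as juxtaposition, $(\beta,\alpha)$ is the space of morphisms $\alpha\to\beta$, and $d(\alpha)$ is the dimension of $\alpha$.
The symbol $\onb(\beta,\alpha)$ stands for a basis that is orthonormal for the categorical trace.

The tube algebra of a rigid $C^*$-tensor category $\cC$ is $\cA=\bigoplus_{i,j,\alpha\in\Irr(\cC)}(i\alpha,\alpha j)$.
It has local units $p_i$, a counit $\varrho$ and a trace $\tau$, and it generates a semifinite von Neumann algebra $\cM$.
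The corner $p_\eps\cdot\cA\cdot p_\eps$ is the fusion algebra of $\cC$, on which $\varrho(\alpha)=d(\alpha)$ and $\tau(\alpha)=\delta_{\alpha,\eps}$ for $\alpha\in\Irr(\cC)$.

The only products that we need are those of $\cA\cdot p_\eps$ with the fusion algebra.
For an arbitrary object $\alpha$, a morphism $V\in(i\alpha,\alpha)$ defines the element
\begin{equation}\label{eq:bracket}
[V]=\sum_{\gamma\in\Irr(\cC)}\ \sum_{U\in\onb(\alpha,\gamma)}d(\gamma)\,(1\otimes U^*)VU\ \in\ \cA\cdot p_\eps\,,
\qquad\text{and}\qquad [V]\cdot\beta=[V\otimes 1_\beta]\,.
\end{equation}
The same sum may be computed from any orthogonal decomposition of $\alpha$ into irreducibles.

A \emph{unitary representation} of $\cC$ is a nondegenerate right Hilbert $\cA$-module $\cK$.
With $\cK^0$ denoting the linear span of the spaces $\cK\cdot p_i$, one defines \cite{psv,krvv}
\[
H_k(\cC;\cK)=\Tor^{\cA}_k(\cK^0,\CC)\,,\qquad H^k(\cC;\cK)=\Ext_{\cA}^k(\CC,\cK^0)\,,
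\]
and $\beta_k^{(2)}(\cC)=\dim_{\cM}H_k(\cC;L^2(\cA))$.

The universal $C^*$-algebra $C_u(\cC)$ of \cite{pv} is a completion of the fusion algebra to which $\varrho$ extends.
By \cite[\S5]{pv}, $\cC$ has \emph{property}~(T) if and only if there is a nonzero projection $p\in C_u(\cC)$ with $\alpha p=d(\alpha)p$ for all $\alpha\in\Irr(\cC)$.
The standard invariant of an extremal subfactor $N\subset M$ has property~(T) if and only if the associated category of $M$-$M$-bimodules does, and its $L^2$-Betti numbers are those of this category \cite{pv,psv}.

\subsection{Path categories and the Fibonacci category}

Let $\Gamma$ be a locally finite directed graph whose edges are coloured by a set $S$.
For a word $\bu$ in $S$ and vertices $x,y$, let $\Omega_\bu(x,y)$ be the Hilbert space with orthonormal basis the paths from $x$ to $y$ whose sequence of colours is $\bu$.
We call $\bu$ the \emph{type} of such a path.

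The \emph{path category} $\cP(\Gamma)$ has the words in $S$ as its objects.
A morphism $f:\bu\to\bv$ is a family of linear maps $f(x,y):\Omega_\bu(x,y)\to\Omega_\bv(x,y)$.
Concatenation of paths gives identifications
\[
\Omega_{\bu\bv}(x,y)=\bigoplus_z\Omega_\bu(x,z)\otimes\Omega_\bv(z,y)\,,
\]
which make $\cP(\Gamma)$ into a strict tensor $*$-category.

Let $\cF$ be the unitary Fibonacci category, taken to be strict, with irreducible objects $\eps$ and $X$ and $d(X)=\varphi$.
Its standard $F$-symbols \cite[\S5.3]{rsw} can be stated as follows.
There are isometries $\iota_0\in(XX,\eps)$ and $\iota_1\in(XX,X)$ with $\iota_0\iota_0^*+\iota_1\iota_1^*=1$ and
\begin{equation}\label{eq:F}
\begin{aligned}
(1\otimes\iota_1)\iota_0&=(\iota_1\otimes1)\iota_0\,,\\
1\otimes\iota_0&=F_{00}\,(\iota_0\otimes1)+F_{10}\,(\iota_1\otimes1)\iota_1\,,\\
(1\otimes\iota_1)\iota_1&=F_{01}\,(\iota_0\otimes1)+F_{11}\,(\iota_1\otimes1)\iota_1\,,
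\end{aligned}
\qquad
F=\begin{pmatrix}\varphi^{-1}&\varphi^{-1/2}\\ \varphi^{-1/2}&-\varphi^{-1}\end{pmatrix}.
\end{equation}
Note that $F$ is a self-adjoint unitary.

Let $\Phi$ be the one-coloured graph with vertices $0,1$ and edges $0\to1$, $1\to0$ and $1\to1$.
Write $\Omega_k(a,b)$ for the span of its paths of length $k$ from $a$ to $b$.
To the three edges we assign, in order, the isometries $1_X$, $\iota_0$ and $\iota_1$; the edge $a\to b$ thus gives an element of $(X^aX,X^b)$, where $X^0=\eps$.
We extend this assignment to paths by the rule $\iota_{\pi\pi'}=(\iota_\pi\otimes1)\iota_{\pi'}$.
This identifies $\Omega_k(a,b)$ unitarily with $(X^aX^k,X^b)$, equipped with the inner product $W^*V\in\CC$.
For a morphism $f\in(X^l,X^k)$, define
\[
\hat f(a,b):\Omega_k(a,b)\to\Omega_l(a,b):\ V\mapsto(1_{X^a}\otimes f)V\,.
\]

\begin{lemma}\label{lem:fib}
\begin{enumerate}[(i)]
\item The map $f\mapsto\hat f$ is a strict tensor $*$-functor from the tensor powers of $X$ to $\cP(\Phi)$.
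\item If $\hat f(0,0)=0$ and $\hat f(0,1)=0$, then $f=0$.
\item The map $(\hat\iota_0,\hat\iota_1):\Omega_0(a,b)\oplus\Omega_1(a,b)\to\Omega_2(a,b)$ has the following matrix in the path bases. If $(a,b)\neq(1,1)$, both spaces are one-dimensional and the matrix is $1$. If $(a,b)=(1,1)$ and the paths of length two are ordered as $101,111$, the matrix is $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compatibility with compositions and adjoints is clear.
Compatibility with tensor products follows from
$(1\otimes f\otimes f')\iota_{\pi\pi'}=\big((1\otimes f)\iota_\pi\otimes1\big)(1\otimes f')\iota_{\pi'}$.
Statement (ii) holds because $X^k$ is a direct sum of copies of $\eps$ and $X$.
For $a=0$, statement (iii) is true by definition.
For $a=1$, it is \eqref{eq:F}.
\end{proof}

\subsection{Angles between subspaces}

For closed subspaces $L_1,L_2$ of a Hilbert space, with orthogonal projections $p_1,p_2$, put
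$\cos(L_1,L_2)=\|p_1p_2-p_1\wedge p_2\|$.
We need the following estimate of Kassabov \cite[\S4]{kassabov}.

\begin{lemma}\label{lem:kassabov}
If $\cos(L_i,L_j)\leq c_{ij}<1$ for $1\leq i<j\leq3$, then
\[
\cos(L_1\cap L_3,\,L_2\cap L_3)\leq\frac{c_{12}+c_{13}c_{23}}{\sqrt{(1-c_{13}^2)(1-c_{23}^2)}}\,.
\]
\end{lemma}

\section{Rigid \texorpdfstring{$C^*$}{C*}-tensor categories with Hecke fusion rules}

\subsection{The existence theorem}

\begin{theorem}\label{thm:main}
Let $(W,S)$ be a Coxeter system with $S$ finite and $m_{st}\in\{2,3,\infty\}$ for all $s\neq t$.
There is a rigid $C^*$-tensor category $\cC_W$ with $\Irr(\cC_W)=\{X_w\mid w\in W\}$ such that
\[
X_wX_s\cong\begin{cases} X_{ws} & s\notin D(w)\,,\\ X_{ws}\oplus X_w & s\in D(w)\,,\end{cases}
\qquad \overline{X_w}\cong X_{w^{-1}}\,,\qquad d(X_w)=\varphi^{\ell(w)}\,.
\]
In particular, the fusion algebra of $\cC_W$ is $\cH$.
The automorphism group of the Coxeter diagram acts strictly on $\cC_W$ by tensor $*$-automorphisms, permuting the objects $X_s$ accordingly.
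\end{theorem}

We give some examples and consequences before turning to the proof.

\begin{example}
If $W$ is finite, then $\cC_W$ is a unitary fusion category with $|W|$ irreducible objects and global dimension $W(q)$.
Type $A_1$ gives $\cF$.
Type $A_2$ gives a category of rank $6$ and dimension $20+8\sqrt5$, whose fusion rules are those of the category generated by two Fibonacci objects in \cite{imp,liu}.
Type $A_3$ gives rank $24$ and dimension $60\varphi^6$.
\end{example}

\begin{remark}
The hypotheses of Theorem~\ref{thm:main} are the natural ones.
By \cite{ostrik}, the rule $X^2=1+kX$ is realised by a fusion category only for $k=0,1$.
These values correspond to the Hecke parameters $1$ and $\varphi^2$.
The classification in \cite{imp,liu} of categories generated by two Fibonacci objects excludes finite labels $m_{st}\geq4$.
Neither fact is used below.
\end{remark}

\begin{corollary}\label{cor:sub}
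The full $C^*$-tensor subcategories of $\cC_W$ (closed under conjugates, sums and subobjects) are exactly those with irreducible objects $\{X_z\mid z\in W_J\}$ for some $J\subset S$.
In particular, if $W$ is irreducible of affine type, then $\cC_W$ is infinite and each of its proper full subcategories is a fusion category.
\end{corollary}
\begin{proof}
Each $W_J$ gives a subcategory, by the fusion rules.
Conversely, suppose that a subcategory contains $X_w$, and let $s\in D(w)$.
Then $\overline{X_w}X_w\cong X_s\overline{X_{ws}}X_{ws}X_s$ contains $X_sX_s$, and hence $X_s$.
The subcategory therefore also contains $X_{ws}\subset X_wX_s$.
By induction on $\ell(w)$, it contains $X_t$ for every letter $t$ of a reduced word for $w$.
So it is generated by the objects $X_t$, $t\in S$, that it contains.
In irreducible affine type, every proper subset of $S$ is spherical.
\end{proof}

\subsection{Construction of the category}

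Let $\Gamma_W$ be the $S$-coloured graph with vertex set $W$ and the following edges of colour $s$: an edge $x\to xs$ for every $x\in W$, and a loop at $x$ whenever $s\in D(x)$.
Each coset $\{x,xs\}$ then carries a copy of $\Phi$, in which the longer element plays the role of the vertex $1$.
We will define $\cC_W$ in terms of a subcategory of $\cP(\Gamma_W)$.

Fix $r\in S$ and put $\rW=\{y\in W\mid\ell(ry)>\ell(y)\}$.
Every element of $W$ is uniquely of the form $r^ay$ with $a\in\{0,1\}$ and $y\in\rW$.
Given $y\in\rW$ and $s\in S$, the mirror image of (C2) leaves two possibilities.
\begin{itemize}
\item We have $ys\in\rW$. Then $s\in D(ry)$ if and only if $s\in D(y)$. The edges of colour $s$ leaving $r^ay$ are the edges $r^ay\to r^ay'$, where $y\to y'$ is an edge of colour $s$.
\item We have $ys=ry$. The edges of colour $s$ leaving $r^ay$ are the edges $r^ay\to r^by$, where $a\to b$ is an edge of $\Phi$.
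\end{itemize}
Let $\Gamma^r_W$ be the coloured graph on $\rW$ with two kinds of edges.
The \emph{plain} edges are the edges of $\Gamma_W$ with both endpoints in $\rW$.
In addition, there is a \emph{marked} loop of colour $s$ at $y$ whenever $ys=ry$.
For a path $\gamma$ in $\Gamma^r_W$, let $k(\gamma)$ be the number of its steps that are marked loops.

By the description above, a path in $\Gamma_W$ from $r^ay$ to $r^bz$ is the same thing as a pair consisting of a path $\gamma$ in $\Gamma_W^r$ from $y$ to $z$, of the same type, and a path in $\Phi$ from $a$ to $b$ of length $k(\gamma)$.
This bijection respects concatenation.
It gives a decomposition
\begin{equation}\label{eq:decomp}
\Omega_\bu(r^ay,r^bz)=\bigoplus_{\gamma}\Omega_{k(\gamma)}(a,b)\,,
\end{equation}
where $\gamma$ runs over the paths of type $\bu$ from $y$ to $z$ in $\Gamma^r_W$.

\begin{definition}\label{def:linear}
A morphism $f:\bu\to\bv$ in $\cP(\Gamma_W)$ is \emph{$r$-linear} if there are morphisms
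\[
f_{\gamma'\gamma}\in\big(X^{k(\gamma')},X^{k(\gamma)}\big)
\]
in $\cF$, one for each pair of paths $\gamma,\gamma'$ in $\Gamma_W^r$ of types $\bu,\bv$ with the same endpoints, with the following property.
For all $y,z\in\rW$ and $a,b\in\{0,1\}$, the block matrix of $f(r^ay,r^bz)$ with respect to \eqref{eq:decomp} has entries $\widehat{f_{\gamma'\gamma}}(a,b)$.

We denote by $\cD_W$ the collection of morphisms that are $r$-linear for every $r\in S$.
\end{definition}

\begin{lemma}\label{lem:faithful}
The morphisms in $\cD_W$ form a tensor $*$-subcategory of $\cP(\Gamma_W)$.
If $f\in\cD_W$ satisfies $f(e,y)=0$ for all $y\in W$, then $f=0$.
\end{lemma}
\begin{proof}
Fix $r$.
Identity morphisms are $r$-linear.
By Lemma~\ref{lem:fib}(i), linear combinations, adjoints and compositions of $r$-linear morphisms are $r$-linear.
If $f$ and $h$ are $r$-linear, then so is $f\otimes h$.
Indeed, one takes
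\[
(f\otimes h)_{\gamma_1'\gamma_2',\,\gamma_1\gamma_2}=f_{\gamma_1'\gamma_1}\otimes h_{\gamma_2'\gamma_2}
\]
if $\gamma_1$ and $\gamma_1'$ end at the same vertex, and zero otherwise.
This proves the first claim.

For the second, we show by induction on $\ell(x)$ that $f(x,\cdot\,)=0$.
If $x\neq e$, write $x=ry$ with $r\in S$ and $y\in\rW$.
By the induction hypothesis, $\widehat{f_{\gamma'\gamma}}(0,b)=0$ for both values of $b$ and all paths $\gamma,\gamma'$ in $\Gamma_W^r$ that start at $y$.
By Lemma~\ref{lem:fib}(ii), these morphisms $f_{\gamma'\gamma}$ are zero.
Hence $f(ry,\cdot\,)=0$.
\end{proof}

The assignment $f\mapsto\bigoplus_yf(e,y)$ is thus a faithful $*$-functor from $\cD_W$ to finite-dimensional Hilbert spaces.
It follows that $\cD_W$ is a strict $C^*$-tensor category with finite-dimensional morphism spaces and irreducible unit.
We define $\cC_W$ to be its completion with respect to direct sums and subobjects.
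Lemma~\ref{lem:faithful} bounds the morphism spaces from above, and our task is to show that $\cD_W$ contains enough morphisms.

\subsection{Proof of the existence theorem}

There are two steps.
We first show that morphisms can be induced from any parabolic subgroup.
We then produce the required morphisms when $|S|=2$.

\subsubsection{Induction from parabolic subgroups}

Let $J\subset S$.
By (C1), for every $g\in W^J$, the map $z\mapsto gz$ is an isomorphism from $\Gamma_{W_J}$ onto the part of $\Gamma_W$ with vertices in $gW_J$ and colours in $J$.
A path whose type is a word in $J$ stays within one coset $gW_J$.
We can therefore define a strict tensor $*$-functor $\Ind:\cP(\Gamma_{W_J})\to\cP(\Gamma_W)$ by
\[
\Ind(f)(gz,gz')=f(z,z')\qquad\text{for } g\in W^J,\ z,z'\in W_J\,.
\]

\begin{proposition}\label{prop:induction}
The functor $\Ind$ maps $\cD_{W_J}$ into $\cD_W$.
\end{proposition}
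\begin{proof}
Take $f\in\cD_{W_J}$ and $r\in S$.
A path in $\Gamma_W^r$ with colours in $J$ stays within one set $gW_J\cup rgW_J$, $g\in W^J$.
So we may check $r$-linearity on each of these sets separately.
By (C2), there are two cases.

Suppose first that $rg\in W^J$.
After exchanging $g$ and $rg$ if necessary, we have $\ell(rg)>\ell(g)$.
By (C1), $\ell(r^agz)=a+\ell(g)+\ell(z)$ for all $z\in W_J$, so $gW_J\subset\rW$.
All edges of $\Gamma^r_W$ on $gW_J$ with colours in $J$ are then plain, and every path $\gamma$ under consideration has $k(\gamma)=0$.
In this situation, $r$-linearity only asks that the morphism has the same matrix coefficients on $gW_J$ as on $rgW_J$.
This holds for $\Ind(f)$ by definition.

Suppose next that $rg=gs$ with $s\in J$.
Then $r(gz)=g(sz)$ for all $z\in W_J$, and $\ell(r(gz))>\ell(gz)$ if and only if $\ell(sz)>\ell(z)$.
Also, for $t\in J$ we have $(gz)t=r(gz)$ if and only if $zt=sz$.
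Hence $z\mapsto gz$ identifies $\Gamma^s_{W_J}$, including its marked loops, with the part of $\Gamma^r_W$ with vertices in $gW_J$ and colours in $J$.
It also matches the two decompositions \eqref{eq:decomp}.
The $r$-linearity of $\Ind(f)$ on $gW_J$ is therefore the $s$-linearity of $f$.
\end{proof}

\subsubsection{The braid relations}

\begin{proposition}\label{prop:braid}
Let $S=\{s,t\}$.
If $m_{st}=2$, then $\cD_W$ contains a unitary $st\to ts$.
If $m_{st}=3$, then $\cD_W$ contains a unitary $sts\to tst$.
\end{proposition}
\begin{proof}
Suppose that $m_{st}=2$.
The graph $\Gamma_W^s$ has vertices $e,t$, a marked loop of colour $s$ at each of them, and a plain copy of $\Phi$ in colour $t$.
For each edge $y\to z$ of colour $t$ there is one path $\gamma$ of type $st$ and one path $\gamma'$ of type $ts$ from $y$ to $z$.
There are no other paths of these types, and $k(\gamma)=k(\gamma')=1$.
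Putting $U_{\gamma'\gamma}=1_X$ defines an $s$-linear unitary $U:st\to ts$.
All spaces $\Omega_{st}(x,y)$ and $\Omega_{ts}(x,y)$ have dimension at most one, and $U$ sends basis paths to basis paths.
The same construction with $s$ and $t$ exchanged therefore yields $U^*$.
So $U^*$ is $t$-linear, and hence so is $U$.

Now suppose that $m_{st}=3$, and put $w_0=sts=tst$.
The vertices of $\Gamma^s_W$ are $A=e$, $B=t$ and $C=ts$.
Its edges are as follows.
\begin{center}
\begin{tabular}{lll}
colour $s$: & a marked loop at $A$, & plain edges $B\to C$, $C\to B$, $C\to C$;\\
colour $t$: & a marked loop at $C$, & plain edges $A\to B$, $B\to A$, $B\to B$.
\end{tabular}
\end{center}
The next table lists all paths of types $sts$ and $tst$, with the value of $k$ in brackets.
\begin{center}
\begin{tabular}{c|l|l}
endpoints & type $sts$ & type $tst$\\ \hline
$A,C$ & $AABC$ (1) & $ABCC$ (1)\\
$B,B$ & $BCCB$ (1) & $BAAB$ (1)\\
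$B,C$ & $BCCC$ (1) & $BBCC$ (1)\\
$C,A$ & $CBAA$ (1) & $CCBA$ (1)\\
$C,B$ & $CCCB$ (1) & $CCBB$ (1)\\
$C,C$ & $CBBC$ (0), $CCCC$ (1) & $CCCC$ (2)
\end{tabular}
\end{center}
Define an $s$-linear morphism $U:sts\to tst$ by using $1_X$ in each of the first five rows, and the unitary $(\iota_0,\iota_1):\eps\oplus X\to XX$ in the last row.
Then $U$ is unitary.

Since $sC=w_0$, Lemma~\ref{lem:fib}(iii) gives the following description of $U$ in the path bases of $\Gamma_W$.
\begin{enumerate}[(a)]
\item If $(x,y)\neq(w_0,w_0)$, then $\Omega_{sts}(x,y)$ and $\Omega_{tst}(x,y)$ have the same dimension, which is $0$ or $1$. In the latter case, $U(x,y)$ sends the basis path to the basis path.
\item The spaces $\Omega_{sts}(w_0,w_0)$ and $\Omega_{tst}(w_0,w_0)$ are two-dimensional. Their bases consist of one non-constant path, respectively $(w_0,st,st,w_0)$ and $(w_0,ts,ts,w_0)$, followed by the constant path. In these bases, $U(w_0,w_0)=F$.
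\end{enumerate}
Exchanging the roles of $s$ and $t$, we get a $t$-linear unitary $U':tst\to sts$ that is again described by (a) and (b).
Because $F=F^*$, we have $U'=U^*$.
So $U$ is $t$-linear as well, and $U\in\cD_W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s\in S$ and put $J=\{s\}$.
Then $\Gamma_{W_J}=\Phi$, and $\Gamma^s_{W_J}$ consists of a single marked loop.
The morphisms of $\cD_{W_J}$ are thus exactly the $\hat f$ with $f$ in $\cF$.
By Proposition~\ref{prop:induction}, there is a tensor $*$-functor $\cF\to\cC_W$ sending $X$ to the one-letter word $s$.
In particular, $s$ is self-conjugate and $ss\cong\eps\oplus s$.
Every object of $\cC_W$ is a subobject of a direct sum of words, so $\cC_W$ is rigid.

Let $\bu$ be a reduced word for $w\in W$.
There is exactly one path of type $\bu$ starting at $e$, because at each step the only available edge is the one that increases the length.
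This path ends at $w$.
By Lemma~\ref{lem:faithful}, the object $\bu$ is irreducible, and reduced words for different elements of $W$ are non-isomorphic.
By (C4) and Propositions~\ref{prop:induction} and~\ref{prop:braid}, reduced words for the same element are isomorphic.
We let $X_w$ be any reduced word for $w$.

If $s\notin D(w)$, then $X_wX_s\cong X_{ws}$ by definition.
If $s\in D(w)$, then
\[
X_wX_s\cong X_{ws}X_sX_s\cong X_{ws}\oplus X_w\,.
\]
By induction, every word is a direct sum of objects $X_w$, so these exhaust $\Irr(\cC_W)$.
Reversing a reduced word gives $\overline{X_w}\cong X_{w^{-1}}$.
The relation $X_sX_s\cong\eps\oplus X_s$ gives $d(X_s)=\varphi$, whence $d(X_w)=\varphi^{\ell(w)}$.

Finally, a diagram automorphism $\sigma$ permutes the vertices, edges and colours of $\Gamma_W$.
It induces a strict tensor $*$-automorphism of $\cP(\Gamma_W)$ that takes $r$-linear morphisms to $\sigma(r)$-linear ones.
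This automorphism preserves $\cD_W$ and extends to $\cC_W$.
\end{proof}

\section{\texorpdfstring{$L^2$}{L2}-Betti numbers and property (T)}

From now on, $\cA$ is the tube algebra of $\cC_W$, and we identify $p_\eps\cdot\cA\cdot p_\eps$ with $\cH$.
The two meanings of $\varrho$ and of $\tau$ agree under this identification.

\begin{theorem}\label{thm:homology}
For every nondegenerate right $\cA$-module $V$ and all $k\geq0$, there is a natural isomorphism
$\Tor_k^{\cA}(V,\CC)\cong\Tor_k^{\cH}(V\cdot p_\eps,\CC)$.
Moreover, $\beta_k^{(2)}(\cC_W)=b_k^q(W)$.
\end{theorem}

\begin{theorem}\label{thm:T}
Suppose that all $m_{st}$ are finite and that the adjacency matrix of the Coxeter diagram has norm less than $\sqrt5$.
Then $\cC_W$ has property~{\rm(T)}.
\end{theorem}

The affine diagrams $\tilde A_n$ ($n\geq2$), $\tilde D_n$ ($n\geq 4$) and $\tilde E_n$ ($n=6,7,8$) have $n+1$ vertices and norm $2$.
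For them we can say more.

\begin{theorem}\label{thm:affine}
Let $W$ be of type $\tilde A_n$ with $n\geq2$, of type $\tilde D_n$, or of type $\tilde E_n$.
\begin{enumerate}[(i)]
\item The category $\cC_W$ has property~{\rm(T)}.
\item For every unitary representation $\cK$ and every $k\notin\{0,n\}$, both $H_k(\cC_W;\cK)$ and $H^k(\cC_W;\cK)$ vanish.
\item We have $\beta^{(2)}_k(\cC_W)=0$ for $k\neq n$, and $\beta_n^{(2)}(\cC_W)=W(q^{-1})^{-1}>0$.
\end{enumerate}
\end{theorem}

\begin{example}\label{exa:An}
In type $\tilde A_n$, Bott's formula reads $W(t)=(1-t^{n+1})/(1-t)^{n+1}$.
As $q-1=\varphi$, we find that
\[
\beta_n^{(2)}(\cC_W)=\frac{(q-1)^{n+1}}{q^{n+1}-1}=\frac1{\varphi^{n+1}-\varphi^{-n-1}}\,,
\]
to be compared with \eqref{eq:padic}.
For $n=2,3,4$, the values are $1/4$, $1/(3\sqrt5)$ and $1/11$.
For $n=1$, the same expression gives $1/\sqrt5$, which is the value predicted for $\cF*\cF$ by the free product formula of \cite{psv}.
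\end{example}

\begin{remark}
If a category has integer dimensions, then all dimensions in a Morita equivalent category are rational.
So if $S\neq\emptyset$, then $\cC_W$ is not Morita equivalent to the category of a discrete group, nor to the representation category of a compact quantum group of Kac type.
Since $\cC_W$ contains $\cF$, it admits no fibre functor at all.
In the affine case, Corollary~\ref{cor:sub} shows that $\cC_W$ has no infinite proper subcategory, in contrast with $\Rep_f(K)\subset\cC_f(K<G)$.
\end{remark}

\begin{corollary}\label{cor:subfactor}
For every $n\geq2$, there is an irreducible subfactor $N\subset M$ of type $\mathrm{II}_1$ and index $(n+1)\varphi^2$ whose standard invariant has property~{\rm(T)}, and whose only nonzero $L^2$-Betti number is
\[
\beta_n^{(2)}=\frac1{(n+1)(\varphi^{n+1}-\varphi^{-n-1})}\,.
\]
For $n=2$, the index is $(9+3\sqrt5)/2\approx7.85$ and $\beta_2^{(2)}=1/12$.
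\end{corollary}

The proofs occupy the rest of this section.

\subsection{Resolutions of the trivial representation}

For $w\in W$, put $E_w=\bigoplus_{i\in\Irr(\cC_W)}(iX_w,X_w)$.
Then $\cA\cdot p_\eps=\bigoplus_wE_w$ and $E_e=\CC p_\eps$.
The left $\cA$-modules $\cA\cdot P_J$ are projective, and they have the following structure.

\begin{lemma}\label{lem:slide}
Let $J$ be spherical.
\begin{enumerate}[(i)]
\item If $g\in W^J$ and $z\in W_J$, then $E_{gz}\cdot P_J\subset E_g\cdot P_J$.
\item The map $V\mapsto V\cdot P_J$ is a linear bijection from $\bigoplus_{g\in W^J}E_g$ onto $\cA\cdot P_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha=X_g$ and $\beta=X_z$, and identify $X_{gz}$ with $\alpha\beta$.
Take $V\in(i\alpha\beta,\alpha\beta)$.
Let $\gamma$ and $\delta$ range over $\{X_y\mid y\in W_J\}$, so that $W_J(q)P_J=\sum_\gamma d(\gamma)\gamma$.
Decomposing $\beta\gamma$ into irreducibles, \eqref{eq:bracket} gives
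\[
W_J(q)\,[V]\cdot P_J=\sum_{\gamma,\delta}\ \sum_{U\in\onb(\beta\gamma,\delta)}d(\gamma)d(\delta)\,\big[(1_{i\alpha}\otimes U^*)(V\otimes1_\gamma)(1_\alpha\otimes U)\big]\,.
\]
Let $R\in(\beta\bar\beta,\eps)$ belong to a standard solution of the conjugate equations.
By Frobenius reciprocity, we may take $U=(1_\beta\otimes Y^*)(R\otimes1_\delta)$ with $Y$ running through $\onb(\bar\beta\delta,\gamma)$.
The morphism in square brackets is then
\[
(1_{i\alpha}\otimes R^*\otimes1_\delta)(V\otimes YY^*)(1_\alpha\otimes R\otimes1_\delta)\,.
\]
For fixed $\delta$, we have $\sum_{\gamma,Y}d(\gamma)YY^*=1_{\bar\beta\delta}$, since all irreducible subobjects of $\bar\beta\delta$ occur among the $\gamma$.
Put $V'=(1\otimes R^*)(V\otimes1_{\bar\beta})(1\otimes R)\in(i\alpha,\alpha)$.
We conclude that
\[
W_J(q)\,[V]\cdot P_J=\sum_\delta d(\delta)[V'\otimes1_\delta]=W_J(q)\,[V']\cdot P_J\,,
\]
which proves (i).

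The map in (ii) is surjective by (i) and (C1).
If $V\in E_g$ with $g\in W^J$, then $V\cdot X_z\in E_{gz}$ for all $z\in W_J$.
So $V\cdot P_J$ lies in $\bigoplus_{z\in W_J}E_{gz}$, and its component in $E_g$ is $W_J(q)^{-1}V$.
This gives injectivity.
\end{proof}

We now write down two complexes of left $\cA$-modules.
The first has terms
\begin{equation}\label{eq:res1}
R_k=\bigoplus_{J_0\subsetneq\cdots\subsetneq J_k}\cA\cdot P_{J_0}\,,
\end{equation}
with the same indexing set and differentials as \eqref{eq:davis}.
The augmentation $R_0\to\CC$ is $\varrho$ on each summand.

The second is defined when $W$ is irreducible affine with $|S|=n+1$.
Order $S$, and put $\sgn(J,s)=(-1)^{\#\{t\in J\,\mid\, t<s\}}$ for $s\notin J$.
We abbreviate $J\cup\{s\}$ to $Js$.
The terms are
\begin{equation}\label{eq:res2}
R'_k=\bigoplus_{|J|=n-k}\cA\cdot P_J\,,\qquad 0\leq k\leq n\,.
\end{equation}
For $k\geq1$, the differential sends $V\in\cA\cdot P_J$ to $\sum_{s\notin J}\sgn(J,s)\,V\cdot P_{Js}$.
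On the summand of $R_0'$ with $J=S\setminus\{s\}$, the augmentation is $\sgn(J,s)\varrho$.

\begin{proposition}\label{prop:resolution}
Both \eqref{eq:res1} and \eqref{eq:res2} are projective resolutions of the trivial $\cA$-module $\CC$.
\end{proposition}
\begin{proof}
Filter $\cA\cdot P_J$ by the subspaces $\sum_{\ell(w)\leq m}E_w\cdot P_J$, $m\geq0$, and place $\CC$ in filtration degree $0$.
By Lemma~\ref{lem:slide}, the associated graded space of $\cA\cdot P_J$ is $\bigoplus_{w\in W^J}E_w$.
For $J\subset J'$, right multiplication by $P_{J'}$ maps $\cA\cdot P_J$ to $\cA\cdot P_{J'}$ and preserves the filtration.
The induced map on $E_w$ is the identity if $w\in W^{J'}$.
It is zero otherwise, because then $E_w\cdot P_{J'}\subset E_g\cdot P_{J'}$ with $\ell(g)<\ell(w)$.

In both cases, the associated graded complex is therefore a direct sum over $w\in W$ of $E_w$ tensored with a finite combinatorial complex.
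The filtration is exhaustive and bounded below, so it suffices to show that these combinatorial complexes are exact.

Consider \eqref{eq:res1}.
Let $Z$ be the order complex of the poset of spherical subsets, and $Z_w$ that of the subposet $\{J\mid J\cap D(w)\neq\emptyset\}$.
The complex $Z$ is a cone with apex $\emptyset$.
For $w=e$, the combinatorial complex is the augmented chain complex of $Z$, which is exact.
For $w\neq e$, it is spanned by the chains with $J_0\cap D(w)=\emptyset$, so it is the relative chain complex of $(Z,Z_w)$.
The set $D(w)$ is nonempty and spherical by (C3), and the inclusions $J\supset J\cap D(w)\subset D(w)$ contract $Z_w$ to a point.
Hence the relative chain complex is exact.

Consider \eqref{eq:res2}.
The combinatorial complex for $w$ is spanned by all subsets $J$ of $S\setminus D(w)$, where for $w=e$ the subset $J=S$ corresponds to the term $\CC$.
The differential is $J\mapsto\sum_s\sgn(J,s)Js$, with $s$ ranging over $S\setminus(D(w)\cup J)$.
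This is the augmented cochain complex of a simplex with vertex set $S\setminus D(w)$.
That set is nonempty by (C3), since $W$ is infinite, so the complex is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Multiplying \eqref{eq:res1} on the left by $p_\eps$ yields a projective resolution of the trivial $\cH$-module, with terms $\bigoplus\cH P_{J_0}$.
Both $\Tor$ spaces are thus computed by the same complex, with terms $\bigoplus V\cdot P_{J_0}$.

Now take $V=L^2(\cA)^0$.
We get a finite complex of Hilbert $\cM$-modules $\bigoplus L^2(\cM)P_{J_0}$ of finite dimension.
The dimension of its $k$-th homology equals that of its reduced homology \cite[Appendix~A]{kpv}, which is the trace of the projection onto the kernel of the Laplacian.
The Laplacian is right multiplication by a matrix over $\cH$.
The trace of its kernel projection is determined by its moments, and so depends only on the restriction of $\tau$ to $\cH$.
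The same matrix is the Laplacian of \eqref{eq:davis}, so this trace is $b_k^q(W)$.
\end{proof}

\subsection{Spectral estimates}

Put $c_{st}=0$ if $m_{st}=2$ and $c_{st}=1/\sqrt5$ if $m_{st}=3$.
When all labels are finite, let $G$ be the matrix with diagonal entries $1$ and off-diagonal entries $-c_{st}$.
The hypothesis of Theorem~\ref{thm:T} implies that $G$ is positive definite.

\begin{lemma}\label{lem:angle}
If $m_{st}<\infty$, then $\|P_sP_t-P_{\{s,t\}}\|\leq c_{st}$ in every $*$-representation of $\cH$.
\end{lemma}
\begin{proof}
Put $J=\{s,t\}$.
If $m_{st}=2$, then $P_sP_t=P_J$.
If $m_{st}=3$, then expanding $P_s=(1+\varphi X_s)/(1+q)$ gives
\[
W_J(q)P_J=(1+q)P_s+\varphi(1+q)^2P_sX_tP_s\,,\qquad W_J(q)=(1+q)(1+q+q^2)\,.
\]
Since $q+q^{-1}=3$, it follows that
\[
P_sP_tP_s=\frac{P_s+\varphi P_sX_tP_s}{1+q}=\frac{q}{(1+q)^2}P_s+\frac{1+q+q^2}{(1+q)^2}P_J=\tfrac15P_s+\tfrac45P_J\,.
\]
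Hence $(P_sP_t-P_J)(P_sP_t-P_J)^*=\frac15(P_s-P_J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
The elements $1-X_s=-X_s^{-1}$ satisfy the quadratic and braid relations, so $X_s\mapsto1-X_s$ defines a $*$-automorphism of $\cH$.
It sends $P_s$ to $Q_s=1-P_s$.
Let $Q_{st}$ be the image of $P_{\{s,t\}}$.
Then $Q_{st}\leq Q_s,Q_t$, and $\|Q_sQ_t-Q_{st}\|\leq c_{st}$ by Lemma~\ref{lem:angle}.
For a vector $\xi$ in any $*$-representation, this gives
\[
\operatorname{Re}\langle Q_s\xi,Q_t\xi\rangle
=\|Q_{st}\xi\|^2+\operatorname{Re}\big\langle(Q_tQ_s-Q_{st})Q_s\xi,Q_t\xi\big\rangle
\geq-c_{st}\|Q_s\xi\|\,\|Q_t\xi\|\,.
\]
Put $\Delta=\sum_sQ_s$, and let $\lambda>0$ be the smallest eigenvalue of $G$.
Summing over $s$ and $t$, we find that
\begin{equation}\label{eq:gap}
\|\Delta\xi\|^2\geq\lambda\sum_s\|Q_s\xi\|^2=\lambda\langle\Delta\xi,\xi\rangle\,.
\end{equation}
So the spectrum of $\Delta$ in $C_u(\cC_W)$ is contained in $\{0\}\cup[\lambda,\infty)$, and the spectral projection $p$ at $0$ belongs to $C_u(\cC_W)$.
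It is nonzero because $\varrho(\Delta)=0$.
We have $Q_sp=0$, i.e.\ $X_sp=\varphi p$, for all $s$.
Hence $X_wp=d(X_w)p$ for all $w$.
\end{proof}

For higher degrees we use the following form of Garland's argument (compare \cite{dj,go}).
We include a proof for completeness.

\begin{lemma}\label{lem:garland}
Let $(L_s)_{s\in S}$ be closed subspaces of a Hilbert space $L_\emptyset$ with $\cos(L_s,L_t)\leq c_{st}$, and assume that $G$ is positive definite.
For $J\subset S$, let $\pi_J$ be the projection onto $L_J=\bigcap_{s\in J}L_s$.
Put $C^j=\bigoplus_{|J|=j}L_J$ and define
\[
\partial:C^j\to C^{j+1}:\quad \partial\xi=\sum_{s\notin J}\sgn(J,s)\,\pi_{Js}\xi\qquad\text{for }\xi\in L_J\,.
\]
Then both $(C^\bullet,\partial)$ and the adjoint complex are exact at $C^j$ for every $j\geq1$.
\end{lemma}
\begin{proof}
We claim that for each $I\subsetneq S$ there is a positive definite matrix $G^I$ indexed by $S\setminus I$, with diagonal entries $1$ and off-diagonal entries $-c^I_{st}$, such that $\cos(L_{Is},L_{It})\leq c^I_{st}$.
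Take $G^\emptyset=G$.
Given $G^I$ and $r\notin I$, the Schur complement of the entry $(r,r)$ is positive definite.
It has diagonal entries $1-(c^I_{sr})^2$ and off-diagonal entries $-(c^I_{st}+c^I_{sr}c^I_{tr})$.
Rescale it to have unit diagonal.
By Lemma~\ref{lem:kassabov}, the result is a valid choice of $G^{Ir}$, which proves the claim.

Let $\mu>0$ be a lower bound for the eigenvalues of all the $G^I$, and take $\xi=(\xi_J)\in C^j$ with $j\geq1$.
In the sums below, $I$ runs over the subsets of size $j-1$, and $s,t\notin I$.
We have
\begin{align*}
\|\partial^*\xi\|^2&=\sum_I\sum_{s,t}\sgn(I,s)\sgn(I,t)\,\langle\xi_{Is},\xi_{It}\rangle\,,\\
\|\partial\xi\|^2&\geq-\sum_I\sum_{s\neq t}\sgn(I,s)\sgn(I,t)\,\langle\pi_{Ist}\xi_{Is},\xi_{It}\rangle\,.
\end{align*}
In the second line, we dropped the nonnegative diagonal terms and used the identity $\sgn(Is,t)\sgn(It,s)=-\sgn(I,s)\sgn(I,t)$.
Since $|\langle(1-\pi_{Ist})\xi_{Is},\xi_{It}\rangle|\leq c^I_{st}\|\xi_{Is}\|\,\|\xi_{It}\|$, adding the two lines gives
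\[
\|\partial^*\xi\|^2+\|\partial\xi\|^2\geq\mu\sum_I\sum_s\|\xi_{Is}\|^2=j\mu\|\xi\|^2\,.
\]
So $\partial\partial^*+\partial^*\partial$ is invertible on $C^j$.
It follows that $C^j$ is the orthogonal direct sum of $\partial C^{j-1}$ and $\partial^*C^{j+1}$, which gives both exactness statements.
\end{proof}

\subsection{The affine case and subfactors}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Part (i) is a special case of Theorem~\ref{thm:T}.

For (ii), put $L_\emptyset=\cK\cdot p_\eps$ and $L_s=\cK\cdot P_s$.
Then $L_J=\cK\cdot P_J$ for all $J\subsetneq S$, and Lemma~\ref{lem:garland} applies by Lemma~\ref{lem:angle}.
By the resolution \eqref{eq:res2}, the homology of $\cC_W$ with coefficients in $\cK$ is that of the truncated complex
\[
0\to C^0\to C^1\to\cdots\to C^n\to0\,,
\]
where $C^j$ sits in homological degree $n-j$.
Applying the involution of $\cA$ to \eqref{eq:res2} gives a resolution by right modules, which shows that the adjoint complex computes the cohomology.
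So (ii) follows from Lemma~\ref{lem:garland}.
The lemma also gives
\begin{equation}\label{eq:extremes}
H_0(\cC_W;\cK)\cong C^{n+1}=\bigcap_sL_s\,,\qquad H_n(\cC_W;\cK)=L_\emptyset\cap\bigcap_sL_s^\perp\,.
\end{equation}

For (iii), take $\cK=L^2(\cA)$.
The two spaces in \eqref{eq:extremes} are $L^2(\cM)z_0$ and $L^2(\cM)z_n$, where $z_0=\bigwedge_sP_s$ and $z_n=\bigwedge_s(p_\eps-P_s)$.
These are spectral projections of elements of $\cH$, so their traces can be computed on $\ell^2(W)$.
By \eqref{eq:hecke}, a vector $\xi=\sum_w\xi_wX_w$ satisfies $\xi X_s=\kappa\xi$ for all $s$, with $\kappa\in\{\varphi,-\varphi^{-1}\}$, if and only if $\xi_w=\kappa^{\ell(w)}\xi_e$ for all $w$.
For $\kappa=\varphi$, there is no nonzero square-summable solution, so $\tau(z_0)=0$.
For $\kappa=-\varphi^{-1}$, the solution $\eta$ with $\eta_e=1$ has $\|\eta\|^2=W(q^{-1})$.
This is finite because $W$ has polynomial growth.
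Hence $z_n$ acts on $\ell^2(W)$ as the projection onto $\CC\eta$, and
\[
\beta_n^{(2)}(\cC_W)=\tau(z_n)=\frac{|\langle\eta,X_e\rangle|^2}{\|\eta\|^2}=\frac1{W(q^{-1})}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subfactor}]
Let $W$ be of type $\tilde A_n$, and write $X_0,\ldots,X_n$ for the generating objects, in cyclic order.
By Theorem~\ref{thm:main}, the rotation of the diagram defines a strict action of $\ZZ/(n+1)\ZZ$ on $\cC_W$.
Let $\tilde\cC$ be the crossed product.
It is generated by $\cC_W$ and an invertible object $\theta$ of order $n+1$ with $\theta X_j\cong X_{j+1}\theta$, and it contains $\cC_W$ with index $n+1$.

By the scaling formula of \cite[\S3]{krvv}, we have $\beta_k^{(2)}(\cC_W)=(n+1)\beta_k^{(2)}(\tilde\cC)$ for all $k$.
So $\tilde\cC$ has the stated $L^2$-Betti numbers, by Example~\ref{exa:An}.
The estimate \eqref{eq:gap} holds in $C_u(\tilde\cC)$, and $\Delta$ commutes with $\theta$.
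Multiply the spectral projection of $\Delta$ at $0$ by $(n+1)^{-1}\sum_k\theta^k$.
The result is a projection on which $\varrho$ takes the value $1$, and on which every irreducible object acts by its dimension.
Thus $\tilde\cC$ has property~(T).

The group algebra $\bigoplus_k\theta^k$ is a Q-system in $\tilde\cC$.
Since $X_0$ is self-conjugate, so is
\[
Q=X_0\Big(\bigoplus_{k=0}^n\theta^k\Big)X_0\cong\eps\oplus X_0\oplus\bigoplus_{k=1}^nX_0X_k\theta^k\,.
\]
It contains $\eps$ exactly once, and $d(Q)=(n+1)\varphi^2$.
The subcategory generated by $Q$ contains, in turn, $X_0$, then $X_1\theta\subset X_0(X_0X_1\theta)$, then $X_1\subset(X_1\theta)\overline{(X_1\theta)}$, and then $\theta\subset X_1(X_1\theta)$.
It is therefore all of $\tilde\cC$.

By \cite{bhp}, we can realise $\tilde\cC$ as a category of bifinite bimodules over a $\mathrm{II}_1$ factor $M$.
The Q-system $Q$ then defines an irreducible inclusion $M\subset M_1$ of index $d(Q)$, with $L^2(M_1)\cong Q$ as an $M$-$M$-bimodule.
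Let $N\subset M$ be a downward basic construction.
This subfactor is irreducible, hence extremal, and its category of $M$-$M$-bimodules is $\tilde\cC$.
\end{proof}

\section{Concluding remarks}

The question at the end of \cite{val} concerns the contrast between the categories $\cC_f(K<G)$, whose $L^2$-Betti numbers vanish, and the inclusions coming from Hecke pairs, whose $L^2$-Betti numbers are those of $G$.
Our results show that this contrast is not a feature of tensor categories in general.
The Steinberg representation, which carries the $L^2$-homology of a $p$-adic group, does the same for the tube algebra of $\cC_W$.
Informally, $\cC_W$ behaves like a group acting on a building of thickness $q+1$ in which the stabiliser of a chamber is trivial.
There is then no analogue of the infinite subcategory $\Rep_f(K)$ that is responsible for the vanishing in \cite{val}.

In affine type, $\cC_W$ also shares features with lattices in $p$-adic groups: it is discrete and finitely generated, and it has property~(T).
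Arithmetic lattices have many finite quotients, which suggests the following problem.

\begin{question}
Let $W$ be as in Theorem~\ref{thm:affine}.
Does $\cC_W$ admit a unitary tensor functor to a fusion category?
\end{question}

In finite type, we have not determined the Drinfeld centres of the categories $\cC_W$, nor whether $\cC_W$ is the only category with its fusion rules.
It would also be interesting to know whether other values of $q$ can be reached by replacing the Fibonacci category with a near-group category, whose invertible objects would play the role of the chamber stabiliser.

\end{document}
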